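\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\tM}{\tilde M}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\Hyp}{\mathsf{Hyp}}
\newcommand{\Prod}{\mathsf{Prod}}
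\newcommand{\Br}{\mathrm{Br}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}

\title[Invertible phases and maximally mixed ancillas]{The chiral central charge classifies two-dimensional invertible phases up to maximally mixed ancillas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bosonic invertible phases in two dimensions are conjectured to be classified by the chiral central charge. We prove that this invariant is complete once maximally mixed qubits are allowed as ancillas. Using modular theory, we assign a real number $c_-$ to every invertible state on $\ZZ^2$. For the state built from a holomorphic conformal net it is the central charge. We show that two invertible states have the same $c_-$ if and only if a finite-depth circuit converts one into the other, to arbitrary accuracy in norm, with the help of maximally mixed ancillas that are returned unchanged. Equivalently, $c_-$ is a complete invariant of invertible quasi-local algebras over $\ZZ$, and of quantum cellular automata over $\ZZ^2$, after stabilization by the hyperfinite $\mathrm{II}_1$ factor. Stabilization by the injective $\mathrm{III}_1$ factor makes every phase trivial.
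\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gapped phase of matter is invertible if stacking it with a suitable second phase gives the trivial one \cite{Kit13}. Such phases have no anyons, and they are the first interacting phases for which one can hope to find a complete list. In one dimension the list is known \cite{KSY}. In two dimensions, bosonic invertible phases are expected to be distinguished by a single number, the chiral central charge $c_-$ of their edge modes, and to be multiples of Kitaev's $E_8$ phase \cite{Kit06}. The classification of invertible field theories predicts the same answer \cite{FrHo}.

Jones, Sopenko and Thorngren \cite{JST} have put this problem in an algebraic form. Working with infinite-dimensional Hilbert spaces on the sites, they identify the group $\IP(\ZZ^2)$ of invertible phases with the group of quantum cellular automata (QCA) over $\ZZ^2$ modulo circuits, and with the Brauer group $\Br(\ZZ)$ of invertible quasi-local algebras on the line. They obtain a phase from every holomorphic conformal net, and conjecture that these groups are infinite cyclic and generated by $E_8$.

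The conjecture makes two demands. One must construct the invariant, and one must show that nothing else distinguishes phases. On the first there has been real progress, notably through the permutation indices of Sopenko \cite{Sop24,Sop25} and the modular commutator \cite{KSKA,Yang}. The second asks us to produce a circuit from the vanishing of a number, and we know of no such result for general interacting states in two dimensions. The closest is the theorem of Freedman and Hastings that two-dimensional QCA with finite-dimensional sites are composed of circuits and shifts \cite{FrHa} (see \cite{KLH} for fermions). Its proof uses finite-dimensional boundary algebras, which a general invertible state does not have.

In this paper we prove completeness for an equivalence relation with one extra resource. Besides the usual ancillas in an unentangled pure state $\omega_0$, we allow qubits in the maximally mixed state $\tau$. They act as a catalyst: the circuit must return them maximally mixed and uncorrelated with everything else. Invertible states and circuits are those of \cite{JST}, and all systems are bosonic.

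\begin{theoremA}
There is a homomorphism $c_-:\IP(\ZZ^2)\to\RR$ such that the following are equivalent for invertible states $\omega,\omega'$ on $\ZZ^2$.
\begin{enumerate}
\item $c_-(\omega)=c_-(\omega')$.
\item For every $\eps>0$, one can add finitely many qubits to each site and find a quantum circuit $\beta$ with
\begin{equation}\label{eq:main}
\big\|(\omega\otimes\omega_0\otimes\tau)\,\beta-\omega'\otimes\omega_0\otimes\tau\big\|<\eps .
\end{equation}
The depth of $\beta$ and the diameter of its gates are bounded independently of $\eps$.
\item Inequality \eqref{eq:main} holds with $\eps=2$ for one such circuit.
\end{enumerate}
\end{theoremA}

The norm in \eqref{eq:main} is that of functionals on the whole infinite system, so $\eps$ is a total error, not an error per site. With infinitely many qubits on each site the conversion can be made exact. The sites then carry the hyperfinite $\mathrm{II}_\infty$ factor $R_\infty$, and we write $\Hyp(X)$ for the corresponding product algebra over $X$. Theorem A is deduced from the following algebraic statement.

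\begin{theoremB}
Two invertible quasi-local algebras $\CA,\CB$ over $\ZZ$ have the same $c_-$ if and only if $\CA\otimes\Hyp(\ZZ)$ and $\CB\otimes\Hyp(\ZZ)$ are bounded spread isomorphic. A QCA $\alpha$ over $\ZZ^2$ has $c_-=0$ if and only if $\alpha\otimes\Id_{\Hyp(\ZZ^2)}$ is a finite-depth circuit of trace-preserving local automorphisms.
\end{theoremB}

The name of the invariant is justified by a computation.

\begin{theoremC}
If $\CA$ is a holomorphic conformal net of central charge $c$, its discretization has $c_-(\CA^{\rm dis.})=c$.
\end{theoremC}

In particular, the $E_8$ phase has infinite order, and a holomorphic net with $c\ne0$ is Brauer non-trivial, as announced in \cite{JST}. The states obtained from any two holomorphic nets of equal central charge satisfy \eqref{eq:main}.

Our last result shows that the flat spectrum of the ancillas is essential. Fix $\lambda_1,\lambda_2\in(0,1)$ with $\log\lambda_1/\log\lambda_2$ irrational.

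\begin{theoremD}
Suppose that $\tau$ may be a product of qubit states with density matrices $\diag(1,\lambda_i)/(1+\lambda_i)$, $i=1,2$. Then condition (2) of Theorem A holds for all invertible states $\omega,\omega'$ on $\ZZ^2$.
\end{theoremD}

The proofs take place on the boundary. Completing an invertible quasi-local algebra in a suitable state gives a factor with a left and a right end. We show that its modular flow can be written as a product of two commuting flows, one for each end (Proposition \ref{prop:exist}). Each of them rescales the weight, and $c_-$ is the rate of rescaling. When the rate is zero we can gauge both flows. The resulting crossed product is injective and semifinite, so by Connes' theorem it is made of pure and maximally mixed qubits. Placed at a single site, it cuts the inverse algebra into two halves (Lemma \ref{lem:cut}), and an Eilenberg swindle removes each half.

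\begin{remark}
We do not prove the conjecture of \cite{JST} itself. By Theorems A and C it is equivalent to two further statements: that $c_-$ takes values in $8\ZZ$, and that states satisfying \eqref{eq:main} for all $\eps$ are already in the same phase. Neither is addressed here. The number of qubits that we add to a site is finite but not uniformly bounded. Our circuits preserve the state of these qubits but may act on them non-trivially. Removing them therefore seems related to the classification of approximate QCA in two dimensions; see \cite{RWW} for the one-dimensional case.
\end{remark}

\begin{remark}
The idea that modular flow detects $c_-$ is due to Kim, Shi, Kato and Albert \cite{KSKA}; see also \cite{Fan,Yang}. Our definition is an operator algebraic relative of theirs that assumes no Markov property. That a gravitational anomaly obstructs tensor factorization was argued in \cite{HOW}. The passage to a semifinite algebra through a crossed product is Takesaki's \cite{Tak}. Invertible subalgebras, generalized shifts and the half-line swindle are taken from \cite{Haah,JST}. Theorem D is a many-body form of embezzlement \cite{vDH}, whose relation to type $\mathrm{III}_1$ factors was found in \cite{LSWW}.
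\end{remark}

\subsection{Notations and conventions}
\begin{itemize}
\item Von Neumann algebras have separable predual, and $\otimes$ is their spatial tensor product. Weights are normal, faithful and semifinite, and $\sigma^\psi$ is the modular group of $\psi$. A \emph{flow} is a continuous action of $\RR$.
\item $R$ is the hyperfinite $\mathrm{II}_1$ factor, $R_\infty=B(\ell^2)\otimes R$, and $F$ is the injective $\mathrm{III}_1$ factor.
\item Commuting algebras $P,Q$ are \emph{in tensor position} if multiplication extends to an isomorphism $P\otimes Q\to P\vee Q$. This property passes to subalgebras and tensor products. A subfactor $P\subset M$ is a \emph{tensor factor} if $M=P\otimes(P'\cap M)$.
\item A \emph{quasi-local algebra} $\CA$ over $X=\ZZ$ or $\ZZ^2$ is an increasing family of von Neumann algebras $\CA_U$, indexed by finite sets $U\subset X$, in which the algebras of disjoint sets commute. For infinite $S$, $\CA_S$ is the $C^*$-algebra generated by the $\CA_U$ with $U\subset S$. Intervals $[a,b)$ are subsets of $\ZZ$.
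\item $U^{+\ell}$ is the $\ell$-neighborhood of $U$. A locally normal isomorphism has \emph{spread} $\ell$ if it and its inverse map the algebra of each $U$ into that of $U^{+\ell}$. Between quasi-local algebras, $\cong$ means a bounded spread isomorphism.
\end{itemize}

\section{Von Neumann algebras}

We use the following standard results.

\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} An element of $P\otimes Q$ lies in $P_0\otimes Q_0$ if and only if its slices by normal functionals lie in $P_0$ and $Q_0$. If $P$ is a factor and $P\otimes1\subset C\subset P\otimes Q$, then $C=P\otimes Q_0$ for some $Q_0\subset Q$ \cite{GK}.
\item\label{V2} Injectivity passes to tensor products, tensor factors, increasing unions and crossed products by $\RR^n$. An injective factor $P$ satisfies $P\otimes F\cong F$, and $P\otimes R_\infty\cong R_\infty$ if $P$ is semifinite \cite{Con76,Haag}. Trace-preserving automorphisms of $R_\infty$, and all automorphisms of $F$, are limits of inner ones in the topology of pointwise norm convergence on the predual \cite{Con75,KST}.
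\item\label{V3} Two weights satisfy $\sigma^\psi_t=\Ad[D\psi:D\phi]_t\circ\sigma_t^\phi$, and every unitary $\sigma^\phi$-cocycle has the form $[D\psi:D\phi]$. Weights on a factor with the same modular group are proportional. An algebra is semifinite if a modular group is implemented by one of its own one-parameter unitary groups. Finally, $F'\cap(F\rtimes_\sigma\RR)=\mathbb C$ for a modular group $\sigma$ of $F$ \cite{Tak}.
\item\label{V4} A continuous surjective homomorphism of Polish groups has a Borel section, a Borel homomorphism of Polish groups is continuous, and a continuous injection of Polish spaces has a Borel inverse \cite{Kech}. The Borel cohomology groups $H^2(\RR,\TT)$ and $H^3(\RR,\TT)$ vanish \cite{Wig}.
\end{enumerate}

By \ref{V4}, a Borel family of inner automorphisms of a factor is implemented by a Borel family of unitaries.

\begin{lemma}\label{lem:flow}
\begin{enumerate}
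\item If an automorphism $\gamma_1\otimes\gamma_2$ of a tensor product of factors is inner, then so are $\gamma_1$ and $\gamma_2$.
\item Let $\gamma$ be a flow on a factor such that $\gamma_t\sigma^\phi_{-t}$ is inner for every $t$. Then $\gamma=\sigma^\psi$ for some weight $\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A non-zero slice $v$ of the implementing unitary satisfies $\gamma_1(x)v=vx$. Then $v^*v$ and $vv^*$ are central, so $v$ is a multiple of a unitary. The same applies to $\gamma_2$.

(2) Write $\gamma_t=\Ad u_t\circ\sigma_t^\phi$ with $u_t$ Borel. Then $u_s\sigma^\phi_s(u_t)u_{s+t}^*$ is a scalar $2$-cocycle, which we can remove by rescaling $u_t$. Now $u$ is a Borel, hence continuous, $\sigma^\phi$-cocycle, and \ref{V3} applies.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\gamma$ be a flow on a factor $Q$, and $\sigma$ a modular group of $F$. Then $(F\otimes Q)\rtimes_{\sigma\otimes\gamma}\RR$ is a factor.
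\end{lemma}
\begin{proof}
Embed it diagonally in $(F\rtimes\RR)\otimes(Q\rtimes\RR)$. A central element commutes with $F$, so by \ref{V3} it lies in $1\otimes(Q\rtimes\RR)$. It is therefore fixed by the dual action on $F\rtimes\RR$, which restricts to the dual action on the diagonal. Hence it lies in the factor $F\otimes Q$, and is a scalar.
\end{proof}

\section{Tracially invertible quasi-local algebras}

A \emph{product algebra} is a quasi-local algebra $T$ with $T_U=\bigotimes_{x\in U}T_x$ for factors $T_x$. We write $\Prod(X,P)$ if all $T_x$ equal $P$. Thus $\Mat(X)=\Prod(X,B(\ell^2))$ and $\Hyp(X)=\Prod(X,R_\infty)$.

\begin{definition}
A quasi-local algebra $\CA$ over $\ZZ$ is \emph{tracially invertible} if $\CA\otimes\tA\cong T$ for some $\tA$ and some product algebra $T$ whose sites are injective semifinite factors. We call this isomorphism a \emph{trivialization}, and treat it as an identification. Two such algebras are \emph{tracially equivalent} if $\CA\otimes\Hyp(\ZZ)\cong\CB\otimes\Hyp(\ZZ)$. By \ref{V2}, the classes form an abelian group $\Br_{\rm tr}(\ZZ)$.
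\end{definition}

The invertible algebras of \cite{JST} are those with a trivialization by $T=\Mat(\ZZ)$. So there is a natural homomorphism $\Br(\ZZ)\to\Br_{\rm tr}(\ZZ)$.

\begin{lemma}\label{lem:tf}
Let $S$ and $T$ be product algebras, and let $S\otimes\tilde S\cong T$ have spread $\ell$. Then $S_U$ is a tensor factor of $T_{U^{+\ell}}$.
\end{lemma}
\begin{proof}
We have $S_U\subset T_{U^{+\ell}}\subset S_U\otimes\big(S_{U^{+2\ell}\setminus U}\otimes\tilde S_{U^{+2\ell}}\big)$. Apply \ref{V1}.
\end{proof}

We say that $\CB$ is \emph{supported on} $Y\subset\ZZ$ if $\CB_U=\CB_{U\cap Y}$ for all $U$.

\begin{lemma}\label{lem:half}
Let $S=\Prod(\ZZ,P)$ with $P=R_\infty$ or $P=F$. If $\CB\otimes\CC\cong S$ and $\CB$ is supported on a half-line, then $\CB\otimes S\cong S$.
\end{lemma}
\begin{proof}
Say that the half-line is $[0,\infty)$ and the spread is $\ell$. Then $\CB\subset S_{\ge-\ell}$ and $S_{<-\ell}\subset\CC$. Let $\CD_U$ consist of the elements of $\CC_{U\cap[-2\ell,\infty)}$ that commute with $S_{<-\ell}$, so that $\CD\subset S_{\ge-\ell}$. If $U\subset[-\ell,\infty)$, an element of $S_U$ lies in $\CB_{U^{+\ell}}\otimes\CC_{U^{+\ell}}$, and its slices in $\CC_{U^{+\ell}}$ commute with $S_{<-\ell}$. It therefore lies in $\CB_{U^{+\ell}}\otimes\CD_{U^{+\ell}}$. Hence $\CB\otimes\CD\cong S_{\ge-\ell}$, and $\CD$ is also supported on a half-line.

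Let $s$ denote translation by one site. The tensor product
$$
\bigotimes_{n\ge0}\big(s^n\CB\otimes s^n\CD\big)=\CB\otimes\bigotimes_{n\ge0}\big(s^n\CD\otimes s^{n+1}\CB\big)
$$
has finitely many non-trivial terms on each finite set. The $n$th bracket on either side is isomorphic to $S_{\ge n-\ell}$ with spread at most $\ell+1$. Tensoring both sides with $S$ gives $S\cong\CB\otimes S$.
\end{proof}

\subsection{Completions}
The invariant will be read off from weak closures of $\CA$. It is convenient to allow an extra factor at each end of the line.

\begin{definition}
A \emph{completion} of $\CA$ is a factor $M=E^L\otimes\pi(\CA)''\otimes E^R$, where $\pi$ is a locally normal factor representation and the \emph{ends} $E^L,E^R$ are injective factors, possibly trivial. We set
$$
M_{<a}=E^L\otimes\pi(\CA_{<a})'',\qquad M_{\ge a}=\pi(\CA_{\ge a})''\otimes E^R .
$$
The completion is \emph{regular} if, for some trivialization $\CA\otimes\tA\cong T$, the representation $\pi$ is the restriction to $\CA$ of the GNS representation of a locally normal product state on $T$. A completion $N$ of a product algebra $T$ \emph{splits} if $N=N_{<a}\otimes T_{[a,b)}\otimes N_{\ge b}$ for all $a\le b$.
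\end{definition}

Every tracially invertible algebra has regular completions. Indeed, the center of $\pi(\CA)''$ commutes with both $\CA$ and $\tA$, so it is central in the factor $\pi(T)''$. Regularity is preserved by tensor products and by bounded spread isomorphisms.

\begin{lemma}\label{lem:split}
A regular completion of a product algebra $S$ splits.
\end{lemma}
\begin{proof}
We may ignore the ends. Let $S\otimes\tilde S\cong T$ have spread $\ell$, and work in a product representation of $T$. Put $V=[a-\ell,b+\ell)$. By Lemma \ref{lem:tf}, $S_V$ is a tensor factor of $T''$. The algebras $S_{<a-\ell}''\subset T_{<a}''$ and $S''_{\ge b+\ell}\subset T''_{\ge b}$ are in tensor position and commute with $S_V$. Thus $S''=S_{<a-\ell}''\otimes S_V\otimes S''_{\ge b+\ell}$, which implies the claim.
\end{proof}

Fix a trivialization $\CA\otimes\tA\cong T$ of spread $\ell\geq1$, and completions $M$ of $\CA$ and $\tM$ of $\tA$. We regard $N=M\otimes\tM$ as a completion of $T$. Then
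\begin{equation}\label{eq:incl}
\begin{gathered}
M_{<a-\ell}\otimes\tM_{<a-\ell}\subset N_{<a}\subset M_{<a+\ell}\otimes\tM_{<a+\ell},\\
M_{\ge a+\ell}\otimes\tM_{\ge a+\ell}\subset N_{\ge a}\subset M_{\ge a-\ell}\otimes\tM_{\ge a-\ell}.
\end{gathered}
\end{equation}
In particular $M$ is generated by $M_{<a+\ell}$ and $M_{\ge a-\ell}$, and likewise for $\tM$. If both completions are regular, $N$ splits by Lemma \ref{lem:split}. In that case $N$, $M$ and $\tM$ are injective by \ref{V2}.

\section{An invariant of quasi-local algebras over $\ZZ$}

\begin{definition}
Let $M$ be a completion of $\CA$. \emph{Half-flows on $M$ separated by $[a,b)$} are commuting flows $\alpha^L,\alpha^R$ such that
\begin{itemize}
\item $\alpha^L$ fixes $M_{\ge a}$ pointwise, and $\alpha^R$ fixes $M_{<b}$ pointwise;
\item $\alpha^L_t\alpha^R_t=\sigma^\psi_t$ for some weight $\psi$ on $M$.
\end{itemize}
\end{definition}

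Since $\alpha^L$ commutes with $\sigma^\psi$, the weight $\psi\circ\alpha^L_s$ is a multiple of $\psi$. The multiple is measurable and multiplicative in $s$, and $\psi$ is invariant under $\sigma^\psi$. So there is a real number $\kappa$, the \emph{rate} of the half-flows, with
\begin{equation}\label{eq:rate}
\psi\circ\alpha^L_s=e^{\kappa s}\psi,\qquad \psi\circ\alpha^R_s=e^{-\kappa s}\psi .
\end{equation}

\subsection{Existence of half-flows}

\begin{prop}\label{prop:exist}
Let $\CA$ be tracially invertible and let $I$ be a finite interval. Then $\CA$ has a regular completion with half-flows separated by $I$.
\end{prop}
\begin{proof}
Fix a trivialization of spread $\ell$. Choose $a,b$ with $b-a\ge4\ell$ and $I\subset[a+\ell,b-\ell)$. Let $M_0$ and $\tM$ be regular completions of $\CA$ and $\tA$ with trivial ends. Put
$$
M=(F\otimes\tM^{\circ})\otimes M_0\otimes F,
$$
where $\tM^\circ$ is a second copy of $\tM$, regarded as part of the left end. Since $M_0\otimes\tM^\circ$ splits, $M$ has a semifinite tensor factor $T_{[a-2\ell,b+2\ell)}$, and this factor contains $\CA_{[a-\ell,b+\ell)}$. The product of its trace with a faithful normal state on its commutant is a weight on $M$ whose modular group $\sigma$ fixes $\CA_{[a-\ell,b+\ell)}$.

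Now write
$$
N=M\otimes\tM=N_{<a}\otimes T_{[a,b)}\otimes N_{\ge b}.
$$
The outer factors are of type III. The automorphism $\theta=\sigma_t\otimes\Id$ fixes the middle factor, so it restricts to $N_{<a}\otimes N_{\ge b}$. In the first three steps $t$ is fixed. For an automorphism $\gamma$ of a factor $Q$, let $L^2(Q)_\gamma$ be the standard bimodule with the left action twisted by $\gamma$. In any bimodule, let $\langle P\rangle$ be the von Neumann algebra generated by the left and right actions of a subalgebra $P$.

\smallskip
\emph{Step 1: in $L^2(N)_\theta$, the algebras $\langle N_{<a}\rangle$ and $\langle N_{\ge b}\rangle$ are in tensor position.}
Let $m=a+2\ell$, and let $\tilde\sigma,\sigma^-,\sigma^+$ be modular groups of $\tM$, $N_{<m}$, $N_{\ge m}$. Both $\sigma\otimes\tilde\sigma$ and $\sigma^-\otimes\sigma^+$ are modular groups of $N$. By \ref{V3} there is an isomorphism of $N$-bimodules
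$$
L^2(M)_{\sigma_t}\otimes L^2(\tM)_{\tilde\sigma_t}\cong L^2(N_{<m})_{\sigma^-_t}\otimes L^2(N_{\ge m})_{\sigma^+_t}.
$$
By \eqref{eq:incl}, $\langle M_{<m-\ell}\rangle$ acts on the first factor of the right-hand side, and $\langle M_{\ge m+\ell}\rangle$ on the second. So these algebras are in tensor position on $L^2(M)_{\sigma_t}$. The same argument at $t=0$ shows that $\langle \tM_{<m-\ell}\rangle$ and $\langle\tM_{\ge m+\ell}\rangle$ are in tensor position on $L^2(\tM)$. Since $L^2(N)_\theta=L^2(M)_{\sigma_t}\otimes L^2(\tM)$, the claim follows from \eqref{eq:incl}.

\smallskip
\emph{Step 2: $\theta$ is a tensor product up to an inner automorphism.}
On $\CK=L^2(N_{<a}\otimes N_{\ge b})_\theta$, the two algebras of Step 1 generate $B(\CK)$. Being in tensor position, they are type I factors. So $\CK=\CK^L\otimes\CK^R$ for an $N_{<a}$-bimodule $\CK^L$ and an $N_{\ge b}$-bimodule $\CK^R$. The left and right actions on $\CK$ are each other's commutants, so the same holds on $\CK^L$ and $\CK^R$. As $N_{<a}$ is of type III, $\CK^L$ is standard as a right module. Hence $\CK^L\cong L^2(N_{<a})_{\beta^L}$ for an automorphism $\beta^L$, and similarly on the right. Extending $\beta^L$ and $\beta^R$ to $N$ by the identity, we get
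$$
\theta=\Ad u\circ\beta^L\beta^R,\qquad u\in N_{<a}\otimes N_{\ge b}\ \text{ unitary}.
$$

\smallskip
\emph{Step 3: $\beta^L$ and $\beta^R$ can be chosen to fix $\tM$.}
Let $v\in N_{<a}$ be a slice of $u$. For $y\in\tM_{<b-\ell}\subset N_{<b}$ we have $yu=u\beta^L(y)$, and hence
\begin{equation}\label{eq:int}
yv=v\beta^L(y).
\end{equation}
This also holds for $y\in\tM_{\ge a+\ell}\subset N_{\ge a}$, which commutes with $v$ and is fixed by $\beta^L$. These two algebras generate $\tM$, so \eqref{eq:int} holds on all of $\tM$.

Let $C$ be the algebra of $2\times2$ matrices over $N_{<a}$ that commute with $\diag(y,\beta^L(y))$ for all $y\in\tM$. Its corner $e_{11}Ce_{22}$ contains every slice of $u$. No non-zero projection of $N_{<a}$ annihilates all these slices, on either side, because $u$ is unitary. So $e_{11}$ and $e_{22}$ have central support $1$ in $C$. They are also properly infinite, since their corners contain $F$ and $\beta^L(F)$, where $F$ is taken from the left end. They are therefore equivalent, which means that \eqref{eq:int} has a unitary solution $v\in N_{<a}$. We replace $\beta^L$ by $\Ad v\circ\beta^L$, and treat $\beta^R$ in the same way.

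Let $G^L$ be the group of $\alpha\in\Aut(M)$ such that $\alpha\otimes\Id$ fixes $N_{\ge a}$, and let $G^R$ be defined likewise with $N_{<b}$. These are commuting closed subgroups. We have shown that for every $t$
\begin{equation}\label{eq:pointwise}
\sigma_t=\Ad w\circ\alpha^L\alpha^R\quad\text{for some }\alpha^L\in G^L,\ \alpha^R\in G^R,\ w\in U(M).
\end{equation}
Here the unitary lies in $M$ because it commutes with $\tM$.

\smallskip
\emph{Step 4: passing to flows.}
The solutions $(t,w,\alpha^L,\alpha^R)$ of \eqref{eq:pointwise} form a closed subgroup of the Polish group $\RR\times\big(U(M)\rtimes(G^L\times G^R)\big)$, and it surjects onto $\RR$. Choose a Borel section $t\mapsto(w_t,\alpha^L_t,\alpha_t^R)$. The product of $\alpha^L_s\alpha^L_t(\alpha^L_{s+t})^{-1}$ with its right-hand analog is inner. By Lemma \ref{lem:flow}(1), applied to $N_{<a}\otimes N_{\ge a}$,
$$
\alpha^L_s\alpha^L_t=\Ad z(s,t)\circ\alpha^L_{s+t}
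$$
for a Borel family of unitaries $z(s,t)\in N_{<a}$. They commute with $\tM$, so they lie in $M\cap N_{<a}$. Since $H^3(\RR,\TT)=0$, we can rescale them so that
$$
\alpha^L_s(z(t,r))\,z(s,t+r)=z(s,t)\,z(s+t,r).
$$
We now use the stabilization trick \cite{PR}. Define unitaries in $B(L^2(\RR))\otimes(M\cap N_{<a})$ by
$$
(v_t\xi)(r)=z(t,r-t)^*\,\xi(r-t).
$$
The cocycle identity gives $v_s\,\alpha^L_s(v_t)\,z(s,t)=v_{s+t}$. So $\Ad v_t\circ(\Id\otimes\alpha^L_t)$ is a Borel action of $\RR$, and hence a flow. Absorb $B(L^2(\RR))$ into the left end, and do the same on the right.

We obtain two commuting flows, which by \eqref{eq:incl} fix $M_{\ge a+\ell}$ and $M_{<b-\ell}$ respectively. At each time their product is a modular automorphism up to an inner one. Lemma \ref{lem:flow}(2) provides the weight $\psi$.
\end{proof}

\subsection{The chiral central charge}

\begin{lemma}\label{lem:cancel}
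Let $\CA\otimes\tA\cong T$ have spread $\ell$, and let $M,\tM$ be completions for which $N=M\otimes\tM$ splits. Suppose that both carry half-flows separated by $[m-\ell,m+\ell)$, with rates $\kappa$ and $\tilde\kappa$. Then $\kappa+\tilde\kappa=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:incl}, $\alpha^L\otimes\tilde\alpha^L$ fixes $N_{\ge m}$, so it has the form $\gamma^L\otimes\Id$ on $N_{<m}\otimes N_{\ge m}$. Similarly $\alpha^R\otimes\tilde\alpha^R=\Id\otimes\gamma^R$. Thus the modular group of $\psi\otimes\tilde\psi$ is $\gamma^L\otimes\gamma^R$. Comparing it with the modular group of a product state and using both parts of Lemma \ref{lem:flow}, we find weights with $\gamma^L=\sigma^{\psi_-}$ and $\gamma^R=\sigma^{\psi_+}$. Then $\psi\otimes\tilde\psi$ is proportional to $\psi_-\otimes\psi_+$, and so is invariant under $\gamma^L\otimes\Id$. But $\gamma^L_s\otimes\Id$ rescales it by $e^{(\kappa+\tilde\kappa)s}$.
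\end{proof}

\begin{prop}\label{prop:inv}
Let $\CA$ be tracially invertible. All half-flows on regular completions of $\CA$ that are separated by a sufficiently long interval have the same rate $\kappa$. The formula
$$
c_-(\CA)=\frac{12}{\pi}\,\kappa
$$
defines a homomorphism $c_-:\Br_{\rm tr}(\ZZ)\to\RR$.
\end{prop}
\begin{proof}
Fix a trivialization of spread $\ell$. Consider two regular completions of $\CA$ with half-flows, separated by intervals of length at least $2\ell$. By Proposition \ref{prop:exist}, $\tA$ has a regular completion with half-flows separated by an interval containing both. By Lemmas \ref{lem:split} and \ref{lem:cancel}, both rates equal $-\tilde\kappa$.

A bounded spread isomorphism transports regular completions and half-flows, shortening the separating interval by a bounded amount. So it preserves $c_-$. Rates add under tensor products. In particular $c_-(\Hyp(\ZZ))=0$, because $\Hyp(\ZZ)\otimes\Hyp(\ZZ)\cong\Hyp(\ZZ)$.
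\end{proof}

\section{Completeness of the invariant}

We first show that a completion of $\CA$, placed at a single site, cuts the inverse algebra in two. The same is true of any enlargement that respects the splitting.

\begin{lemma}\label{lem:cut}
Let $\CA\otimes\tA\cong T$ be a trivialization. Let $M,\tM$ be regular completions, with $\tM$ having trivial ends, and let $N=M\otimes\tM$. Suppose that $\hat M\supset M$ is a factor with
$$
\hat M\otimes\tM=\hat N_-\otimes\hat N_+,\qquad N_{<0}\subset\hat N_-,\quad N_{\ge0}\subset\hat N_+ .
$$
Let $P$ be $R_\infty$ or $F$, and assume $\hat M\otimes P\cong P$. Then $S=\Prod(\ZZ,P)$ satisfies $\tA\otimes S\cong S$ and $\CA\otimes S\cong S$.
\end{lemma}
\begin{proof}
Let $\ell$ be the spread. Let $\CB$ be $\tA$ with the factor $\hat M$ added at the site $0$. Its local algebras are subalgebras of $\hat M\otimes\tM$. Define
$$
\CB^-_U=\CB_{U\cap(-\infty,5\ell)}\cap\hat N_-,\qquad
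\CB^+_U=\CB_{U\cap[-5\ell,\infty)}\cap\hat N_+ .
$$
Multiplication embeds $\CB^-_U\otimes\CB^+_U$ normally in $\CB_U$. We claim that it gives $\CB^-\otimes\CB^+\cong\CB$.

Put $I_x=[x-\ell,x+\ell]$. Since $\tA_U\subset T_{U^{+\ell}}$ and $T_x\subset\CA_{I_x}\otimes\tA_{I_x}$, slicing shows that $\tA_U$ lies in the algebra generated by the $\tA_{I_x}$ with $x\in U^{+\ell}$. For $x<-2\ell$ we have $\tA_{I_x}\subset N_{<0}$, so this algebra lies in $\CB^-_{I_x}$. For $x\ge2\ell$ it lies in $\CB^+_{I_x}$. It remains to prove that
\begin{equation}\label{eq:center}
\CB_{[-3\ell,3\ell)}\subset\CB^-_{[-5\ell,5\ell)}\otimes\CB^+_{[-5\ell,5\ell)} .
\end{equation}

Suppose that $y\in\tM$ commutes with $\tA_{<-3\ell}$ and $\tA_{\ge3\ell}$. By \eqref{eq:incl} it commutes with $N_{<-4\ell}$ and $N_{\ge4\ell}$. Since $N$ splits, $y$ lies in $T_{[-4\ell,4\ell)}$, and so in $\tA_{[-5\ell,5\ell)}$. Consequently, the commutant of $\tA_{<-3\ell}$ and $\tA_{\ge3\ell}$ in $\hat M\otimes\tM$ is contained in $\CB_{[-5\ell,5\ell)}$.

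Now take $z\in\CB_{[-3\ell,3\ell)}$. It commutes with $\tA_{<-3\ell}\subset\hat N_-$ and with $\tA_{\ge3\ell}\subset\hat N_+$. The slices of $z$ in $\hat N_-$ and in $\hat N_+$ therefore commute with both algebras as well. Hence they lie in $\CB^-_{[-5\ell,5\ell)}$ and $\CB^+_{[-5\ell,5\ell)}$. By \ref{V1} this proves \eqref{eq:center}, and the claim.

Since $P$ absorbs $\hat M$ and the sites of $T$, we have $\CB^-\otimes\CB^+\otimes\CA\otimes S\cong S$. Each of $\CB^\pm$ is supported on a half-line, so $\CB^\pm\otimes S\cong S$ by Lemma \ref{lem:half}. Thus $\tA\otimes S\cong\CB\otimes S\cong S$. Tensoring with $\CA$ gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:inj}
The homomorphism $c_-:\Br_{\rm tr}(\ZZ)\to\RR$ is injective.
\end{theorem}
\begin{proof}
Suppose $c_-(\CA)=0$, and fix a trivialization of spread $\ell$. Choose a regular completion $M$ with half-flows of rate $0$, separated by $[-\ell,\ell)$. Add a copy of $F$ to each end, let the corresponding half-flow act on it by the modular group of a faithful normal state, and tensor $\psi$ with these states. The rate is still $0$. Define
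$$
\hat M=M\rtimes_{(\alpha^L,\alpha^R)}\RR^2 ,
$$
and let $\lambda(s,t)$ be the unitaries implementing the action.

By \eqref{eq:rate}, $\psi$ is invariant under $\RR^2$. So the modular group of the dual weight acts as $\sigma^\psi$ on $M$ and fixes every $\lambda(s,t)$ \cite[Chapter X]{Tak}. Since $\sigma^\psi_t=\alpha^L_t\alpha^R_t$, this modular group is $\Ad\lambda(t,t)$. Hence $\hat M$ is semifinite. It is injective by \ref{V2}.

Let $\tM$ be a regular completion of $\tA$ with trivial ends, and $N=M\otimes\tM$. By \eqref{eq:incl}, $\alpha^L\otimes\Id$ acts only on $N_{<0}$, and $\alpha^R\otimes\Id$ only on $N_{\ge0}$. Therefore
$$
\hat M\otimes\tM=(N_{<0}\rtimes\RR)\otimes(N_{\ge0}\rtimes\RR).
$$
Both crossed products are factors by Lemma \ref{lem:factor}, so $\hat M$ is a factor. By Connes' theorem $\hat M\otimes R_\infty\cong R_\infty$. Lemma \ref{lem:cut} now gives $\CA\otimes\Hyp(\ZZ)\cong\Hyp(\ZZ)$.
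\end{proof}

Together with Proposition \ref{prop:inv}, this proves the first assertion of Theorem B. With type III ancillas no gauging is needed.

\begin{prop}\label{prop:III}
Every tracially invertible $\CA$ satisfies $\CA\otimes\Prod(\ZZ,F)\cong\Prod(\ZZ,F)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:cut} with $\hat M=M$ and $P=F$.
\end{proof}

\section{Invertible states and quantum cellular automata}

We recall the results of \cite{JST} that we need. A quantum circuit is a finite composition of layers, each made of unitary gates with disjoint supports of bounded diameter. A pure state $\omega$ on $\Mat(\ZZ^2)$ is invertible if its stack with some other state is obtained from an unentangled state by a circuit. Two states are in the same phase if they are related by a circuit after stacking with $\omega_0$. For a state $\varphi$ on a product algebra $\CN$ over $\ZZ^2$, the boundary algebra at height $n$ is the quasi-local algebra over $\ZZ$ given by
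$$
\CB^{(n)}_\varphi:\ U\longmapsto\pi_\varphi\big(\CN_{U\times[n,\infty)}\big)'' .
$$
By \cite[Theorem A and its proof]{JST}, the maps $\alpha\mapsto\omega_0\alpha$ and $\omega\mapsto\CB^{(0)}_\omega$ induce isomorphisms
$$
\mathrm{QCA}(\ZZ^2)\cong\IP(\ZZ^2)\cong\Br(\ZZ).
$$
Moreover, after stabilization and up to a circuit, every QCA is a \emph{generalized shift}. This means that each row is written as $\Mat(\ZZ)\cong\CA\otimes\tA$, and the factors $\CA$ are moved up by one row. The class of the generalized shift in $\Br(\ZZ)$ is $[\CA]$, up to a sign convention. We define $c_-(\omega)=c_-(\CB_\omega^{(0)})$ and $c_-(\alpha)=c_-(\omega_0\alpha)$.

Write $R_\infty=B(\ell^2)\otimes\bigotimes_{\mathbb N}M_2(\mathbb C)$, and let $\nu$ be the product state on $\Hyp(\ZZ^2)$ that is pure on each $B(\ell^2)$ and maximally mixed on the qubits. Stacking $\nu$ with itself or with $\omega_0$ returns $\nu$, up to an on-site isomorphism. A \emph{tracial circuit} on a product algebra with sites $R_\infty$ is defined like a quantum circuit, except that a gate may be any trace-preserving automorphism of its local algebra.

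\begin{lemma}\label{lem:shift}
Let $\alpha$ be the generalized shift of an invertible algebra $\CA$ with $c_-(\CA)=0$. Then $\alpha\otimes\Id_{\Hyp(\ZZ^2)}$ is a tracial circuit.
\end{lemma}
\begin{proof}
Conjugation by a bounded spread isomorphism preserves tracial circuits. Indeed, by Lemma \ref{lem:tf} a conjugated gate is a trace-preserving automorphism of a tensor factor of a local algebra, extended by the identity. The conjugates of the gates in one layer commute and have bounded supports, so they can be arranged in finitely many layers.

The vertical translation $\mathrm{sh}$ of $\Hyp(\ZZ^2)$ is a tracial circuit, by the construction used for type I sites in \cite{JST}. Choose an isomorphism $w:R_\infty\to R_\infty\otimes R_\infty$. Then $w\otimes w^{-1}$ is a trace-preserving automorphism of three consecutive sites of a column. Applying it to the triples $[3k,3k+3)$ and then to the triples $[3k+2,3k+5)$ translates the column.

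Now add two copies of $\Hyp(\ZZ^2)$. By Theorem \ref{thm:inj}, each row becomes
$$
\big(\CA\otimes\Hyp(\ZZ)\big)\otimes\big(\tA\otimes\Hyp(\ZZ)\big)\cong\Hyp(\ZZ)\otimes\Hyp(\ZZ).
$$
Using this isomorphism on every row conjugates $\alpha\otimes\mathrm{sh}\otimes\Id$ to $\mathrm{sh}\otimes\Id$. So $\alpha\otimes\mathrm{sh}\otimes\Id$ is a tracial circuit, and hence so is $\alpha\otimes\Id\otimes\Id$.
\end{proof}

Let $\CN=\Mat(\ZZ^2)\otimes\Hyp(\ZZ^2)$. Call a locally normal factor state $\varphi$ on $\CN$ \emph{good} if every local algebra is a tensor factor of $\pi_\varphi(\CN)''$. The states $\omega\otimes\nu$ with $\omega$ invertible are good. By Lemma \ref{lem:tf}, so are their images under bounded spread automorphisms. For a good state and any $Y\subset\ZZ^2$, the algebra $\pi_\varphi(\CN_Y)''$ is a factor, because its center commutes with both $\CN_Y$ and $\CN_{Y^c}$. It therefore depends only on the quasi-equivalence class of $\varphi$ on $\CN_Y$.

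\begin{lemma}\label{lem:converse}
Let $\omega,\omega'$ be invertible states. If $(\omega\otimes\nu)\beta$ is quasi-equivalent to $\omega'\otimes\nu$ for a tracial circuit $\beta$, then $c_-(\omega)=c_-(\omega')$.
\end{lemma}
\begin{proof}
Let $\beta_+$ consist of the gates of $\beta$ that are supported in $\ZZ\times[0,\infty)$, and put $\chi=(\omega\otimes\nu)\beta_+$. Since $\beta_+$ restricts to a bounded spread automorphism of this half-plane,
$$
\CB^{(0)}_\chi\cong\CB^{(0)}_{\omega\otimes\nu}\cong\CB^{(0)}_\omega\otimes\Hyp(\ZZ).
$$
For large $n$, the states $\chi$ and $(\omega\otimes\nu)\beta$ agree on $\ZZ\times[n,\infty)$. As $\chi$ is good, the first $n$ rows split off, and
$$
\CB^{(0)}_\chi\cong\Hyp(\ZZ)\otimes\CB^{(n)}_\chi\cong\Hyp(\ZZ)\otimes\CB^{(n)}_{\omega'\otimes\nu}\cong\Hyp(\ZZ)\otimes\CB^{(0)}_{\omega'} .
$$
Proposition \ref{prop:inv} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem B]
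It remains to treat a QCA $\alpha$. If $c_-(\alpha)=0$, then after stabilization $\alpha$ is a circuit times a generalized shift as in Lemma \ref{lem:shift}. So $\alpha\otimes\Id$ is a tracial circuit. Conversely, if $\alpha\otimes\Id$ is a tracial circuit, Lemma \ref{lem:converse} gives $c_-(\omega_0\alpha)=c_-(\omega_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Clearly (2) implies (3). Assume (3), and add infinitely many spectator qubits to each site. Then $(\omega\otimes\nu)\beta$ and $\omega'\otimes\nu$ are factor states at distance less than $2$, so they are quasi-equivalent. Lemma \ref{lem:converse} gives (1).

Assume (1). Write $\omega\approx\omega'$ if $(\omega\otimes\nu)\beta=\omega'\otimes\nu$ for a tracial circuit $\beta$. This equivalence relation is compatible with stacking, and holds for states in the same phase. Let $\tilde\omega'$ be an inverse of $\omega'$. Then $\omega\otimes\tilde\omega'$ is in the phase of $\omega_0\alpha$ for a QCA with $c_-(\alpha)=0$. By Theorem B, $\omega\otimes\tilde\omega'\approx\omega_0$. Stacking with $\omega'$ gives $\omega\approx\omega'$.

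We now replace the gates by unitaries. Write $\beta=\beta_1\cdots\beta_m$ as a product of layers, and let $\varphi_k=(\omega\otimes\nu)\beta_1\cdots\beta_{k-1}$. Let $g$ be a gate of $\beta_k$, supported on $U$. Since $\varphi_k$ is good, it is a normal state on a tensor product $\CN_U\otimes Q$. By \ref{V2}, $g$ is a limit of inner automorphisms of $\CN_U$, and this convergence persists after tensoring with $\Id_Q$. The unitaries of $\CN_U$ that involve only finitely many of the qubits are strongly dense. So we can choose one of them, $u_g$, making
$$
\eps_g=\|\varphi_k\circ g-\varphi_k\circ\Ad u_g\|
$$
as small as we like. Arrange that the sum of the $\eps_g$ over all gates is less than $\eps$, and let $\beta'_k$ be the layer with gates $u_g$.

The gates in a layer have disjoint supports. Replacing them one at a time therefore gives $\|\varphi_k\beta_k-\varphi_k\beta_k'\|\le\sum_{g\in\beta_k}\eps_g$. With $\beta'=\beta'_1\cdots\beta'_m$,
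$$
(\omega\otimes\nu)\beta-(\omega\otimes\nu)\beta'=\sum_{k=1}^m(\varphi_k\beta_k-\varphi_k\beta'_k)\,\beta'_{k+1}\cdots\beta'_m ,
$$
and the right-hand side has norm less than $\eps$. Each site meets at most $m$ gates, so $\beta'$ uses finitely many of its qubits. Discarding the others gives \eqref{eq:main}. The depth and the supports of the gates are those of $\beta$, which does not depend on $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Put infinitely many qubits of each of the two kinds on every site. In the product state they generate the Araki--Woods factor of type $\mathrm{III}_1$, which is $F$. Replace $\Hyp$ by $\Prod(\,\cdot\,,F)$, and allow all local automorphisms as gates. With Proposition \ref{prop:III} in place of Theorem \ref{thm:inj}, the proof of Lemma \ref{lem:shift} applies to every invertible $\CA$. All automorphisms of $F$ are approximately inner by \ref{V2}. So the proof that (1) implies (2) applies to every pair of invertible states.
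\end{proof}

\section{Holomorphic conformal nets}

Let $\CA$ be a holomorphic conformal net with central charge $c$, vacuum vector $\Omega$ and vacuum state $\omega$. Restrict it to $\RR\subset S^1$, and assign the interval $(x-\frac12,x+\frac12)$ to the site $x$. The resulting algebra $\CA^{\rm dis.}$ is invertible \cite[Theorem E]{JST}.

For a smooth vector field $f$ on $S^1$, let $L(f)$ be the smeared stress-energy tensor. The unitaries $e^{itL(f)}$ implement the flow of $f$ and preserve the smooth vectors, and they transform $L$ by the usual Schwarzian law \cite{FeHo}. A diffeomorphism that is the identity on an interval acts trivially on its algebra. We have $\langle\Omega,L(f)\Omega\rangle=0$ and, for vector fields with compact support in $\RR$,
\begin{equation}\label{eq:vir}
\langle\Omega,[L(f_1),L(f_2)]\Omega\rangle=\frac{ic}{24\pi}\int f_1f_2'''\,dx .
\end{equation}
Reversing the line changes the sign of \eqref{eq:vir} and of $c_-$. We orient the line so that \eqref{eq:vir} holds as written.

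\begin{proof}[Proof of Theorem C]
Let $J=(0,1)$. An increasing diffeomorphism $\RR\to J$ agrees on each bounded interval with a diffeomorphism of $S^1$. It therefore defines a locally normal representation of $\CA^{\rm dis.}$ with weak closure $M=\CA(J)$.

We first check that this completion can be used to compute $c_-$. Fix a trivialization $\CA^{\rm dis.}\otimes\tA\cong\Mat(\ZZ)$ of spread $\ell$, and a regular completion $\tM$ with half-flows separated by $[-\ell,\ell)$. For $b-a\ge2\ell$, the algebras $M_{<a}$ and $M_{\ge b}$ are in tensor position by the split property \cite{MTW}. So are $\tM_{<a}$ and $\tM_{\ge b}$, by regularity. By \eqref{eq:incl}, the same holds for $N_{<a}$ and $N_{\ge b}$ when $b-a\ge4\ell$. The type I factor between them is automatically a tensor factor, so $N=M\otimes\tM$ splits. By Lemma \ref{lem:cancel}, half-flows on $M$ separated by $[-\ell,\ell)$ have rate $\frac\pi{12}c_-(\CA^{\rm dis.})$.

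Next we construct such half-flows. By the Bisognano--Wichmann property \cite{BGL}, $\sigma^\omega_t=\Ad e^{itL(f)}$ on $M$, where $f(x)=\pm2\pi x(1-x)$. Let $f_L$ and $f_R$ be obtained by multiplying $f$ by smooth cutoffs that equal $1$ near $0$ and near $1$ respectively, and have small supports. Put
$$
\alpha^L_t=\Ad e^{itL(f_L)}\big|_M,\qquad\alpha^R_t=\Ad e^{itL(f_R)}\big|_M,\qquad h=(f-f_L-f_R)1_J .
$$
The field $h$ is smooth with compact support in $J$. By Haag duality, $u_t=e^{itL(f-h)}e^{-itL(f)}$ lies in $M$. It is a $\sigma^\omega$-cocycle, so $u_t=[D\psi:D\omega]_t$ for a weight $\psi$. Since $f-h=f_L+f_R$ on $J$, we have $\sigma^\psi_t=\alpha^L_t\alpha^R_t$. For small enough cutoffs these half-flows are separated by $[-\ell,\ell)$. Let $\kappa$ be their rate.

Put $\omega_s=\omega\circ\alpha^L_s$ and $\Omega_s=e^{isL(f_L)}\Omega$. By \eqref{eq:rate} and the chain rule for Connes cocycles,
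$$
[D\omega_s:D\omega]_t=e^{i\kappa st}\,\alpha^L_{-s}(u_t)^*\,u_t .
$$
On smooth vectors, $u_t$ has derivative $-iL(h)$ at $t=0$. Hence
$$
i\frac{d}{dt}\Big|_{t=0}\omega\big([D\omega_s:D\omega]_t\big)=-\kappa s-\langle\Omega_s,L(h)\Omega_s\rangle .
$$
The left-hand side is the relative entropy of the states $\omega$ and $\omega_s$, so it is non-negative \cite{OP}. The right-hand side is smooth in $s$ and vanishes at $s=0$. Its derivative there must be zero. Using \eqref{eq:vir}, we get
$$
\kappa=-i\,\langle\Omega,[L(h),L(f_L)]\Omega\rangle=\frac{c}{24\pi}\int_0^1(f-f_L)f_L'''\,dx .
$$
We have $f'''=0$ and $f(0)=0$, while $f_L$ equals $f$ near $0$ and vanishes near $1$. Integration by parts gives
$$
\int_0^1ff_L'''\,dx=f'(0)^2,\qquad\int_0^1f_Lf_L'''\,dx=\tfrac12f'(0)^2 .
$$
Since $f'(0)^2=4\pi^2$, we conclude that $\kappa=\pi c/12$. Thus $c_-(\CA^{\rm dis.})=c$.
\end{proof}

\end{document}
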